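\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain} \textwidth=36pc \textheight=51pc

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GK}{GKdim}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\tr}{tr}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Fp}{\overline{\mathbb{F}}_p}
\newcommand{\Vect}{\mathrm{Vec}}
\newcommand{\St}{\mathrm{St}}

\begin{document}
\title[Cotriangular Hopf algebras of finite GK-dimension]
{Structure of cotriangular Hopf algebras of finite Gelfand-Kirillov dimension}
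\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $H$ be a Hopf algebra of finite Gelfand-Kirillov dimension whose comodule category is that of an affine algebraic group $G$. Then $H$ is a deformation of $\OO(G)$ by a Hopf $2$-cocycle. We show that over $\Fp$ every such cocycle comes from a finite subgroup scheme of $G$, which classifies these Hopf algebras. In characteristic zero we deduce that the square of the antipode of $H$ is unipotent, as conjectured by Etingof and Gelaki, and that a reductive group carrying a minimal cocycle is a finite extension of a torus. As an application, every unitary $2$-cocycle on the dual of a compact Lie group is induced from a subgroup with abelian identity component.
\end{abstract}

\section{Introduction}

A central problem about Hopf algebras of finite Gelfand-Kirillov dimension (GK-dimension) is to say how far they can be from algebraic groups. Zhuang \cite{Z} answered this for connected Hopf algebras in characteristic zero: the associated graded Hopf algebra is the coordinate ring of a unipotent group. From this he derived their ring-theoretic properties and a classification in GK-dimension three. The method rests on the coradical filtration. It gives no information when the coradical is large, for instance when the Hopf algebra is cosemisimple.

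In this paper we consider the first class of Hopf algebras for which that difficulty arises. Let $G$ be an affine algebraic group, and let $H$ be a Hopf algebra whose finite-dimensional comodules form a tensor category equivalent to $\Rep G$. Such an $H$ is cotriangular. By Deligne's theorem \cite{D2}, every affine cotriangular Hopf algebra of finite GK-dimension in characteristic zero arises in this way if supergroups are allowed. The GK-dimension of $H$ is finite exactly when $H$ is a deformation $\OO(G)^J$ of the coordinate ring by a Hopf $2$-cocycle $J$ (Lemma \ref{growth}). Every cocycle comes from a \emph{minimal} cocycle on a closed subgroup of $G$, called its \emph{support}. So the problem is to understand the minimal cocycles.

This has been done for finite groups by Movshev \cite{M}, and for finite group schemes and connected nilpotent groups by Gelaki \cite{G1,G2}. General groups were studied by Etingof and Gelaki \cite{EG}. Our first result solves the problem for all $G$ over the algebraic closure of a finite field.

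\begin{theorem}[Theorem \ref{finite} and Corollary \ref{classification}]
Let $G$ be an affine group scheme of finite type over $\Fp$. Then every Hopf $2$-cocycle on $\OO(G)$ has finite support. Gauge equivalence classes of cocycles correspond bijectively to conjugacy classes of pairs $(K,P)$, where $K\subset G$ is a finite subgroup scheme and $P$ is an irreducible projective representation of $K$ with $(\dim P)^2=\dim\OO(K)$.
\end{theorem}

Etingof and Gelaki conjectured that in characteristic zero the square of the antipode of $\OO(G)^J$ is always unipotent, and they proved this in many cases by quantization theory \cite{EG}. For connected Hopf algebras of finite GK-dimension see \cite{BOZZ}. It has also been open which reductive groups carry a minimal cocycle; see the questions at the end of \cite{EG}. We settle the conjecture and show that such a group has no roots.

\begin{theorem}[Theorems \ref{unipotent} and \ref{reductive}]
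Let $k$ be algebraically closed of characteristic zero, and let $H=\OO(G)^J$ have antipode $S$.
\begin{enumerate}
\item[\textup{(I)}] $S^2$ is unipotent on every finite-dimensional subcoalgebra of $H$.
\item[\textup{(II)}] If the support of $J$ is reductive, then its identity component is a torus.
\end{enumerate}
\end{theorem}

For compact groups the support is automatically reductive. Here the problem goes back to Wassermann \cite{W2} and Landstad \cite{L}, who identified unitary cocycles with ergodic actions of full multiplicity on operator algebras. The expected answer was known for $SU(2)$ \cite{W3} and a few other groups of small rank.

\begin{theorem}[Theorem \ref{compact}]
Every unitary $2$-cocycle on the dual of a compact Lie group is induced from a closed subgroup whose identity component is a torus.
\end{theorem}

This also bears on Woronowicz's problem of finding the compact quantum groups with the fusion rules and dimensions of $SU(n)$ \cite{Wo}. Neshveyev and Yamashita \cite{NY} solved it outside the Kac case. Corollary \ref{SUn} reduces the Kac case to finite extensions of tori.

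The main idea is short. A cocycle turns every representation of $G$ into a module over the affine algebra $H$, and this module remembers the restriction to the support. The Frobenius twists of a faithful representation all have the same dimension, and over a finite field there are only finitely many modules of that dimension. So two Frobenius twists agree on the support, which must then be finite.

A cocycle in characteristic zero usually has every prime in its denominators. In Section \ref{reduction} we reduce the associated tensor functor instead. The passage from tilting modules to all representations there follows an idea of \cite{BEO,CEH}. Reduction modulo $p$ was applied to Hopf actions in \cite{CEW}.

We do not treat supergroups, and in characteristic zero we do not classify the cocycles with non-reductive support. Zhuang's question whether the GK-dimension of an arbitrary Hopf algebra is an integer or infinite is not settled here.

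\section{Preliminaries}\label{pre}

The base field $k$ is always algebraically closed. An \textbf{algebraic group} is an affine group scheme $G$ of finite type over $k$, and $G^0$ is its identity component. Reductive groups need not be connected. If $K$ is a finite group scheme, then $|K|=\dim\OO(K)$ and $k[K]=\OO(K)^*$. Representations are finite-dimensional. We refer to \cite{EGNO} for tensor categories.

A \textbf{fiber functor} is an exact faithful $k$-linear monoidal functor $\omega:\Rep G\to\Vect$. It is not required to respect the symmetry. It determines a Hopf algebra $H_\omega$ whose comodule category is $\Rep G$, and every Hopf algebra with this comodule category is of that form. A Hopf $2$-cocycle $J$ on $\OO(G)$ is the same thing as a monoidal structure on the forgetful functor. In that case $H_\omega$ is the coalgebra $\OO(G)$ with the product
\[a\cdot b=\sum J(a_1,b_1)\,a_2b_2\,J^{-1}(a_3,b_3),\]
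and it is denoted by $\OO(G)^J$. Two cocycles are gauge equivalent when their fiber functors are isomorphic.

\begin{lemma}\label{growth}
The following statements about a fiber functor $\omega$ are equivalent.
\begin{enumerate}
\item[\textup{(I)}] $\GK H_\omega<\infty$;
\item[\textup{(II)}] $\dim\omega(W)=\dim W$ for every $W\in\Rep G$;
\item[\textup{(III)}] $\omega$ is isomorphic to the functor defined by a Hopf $2$-cocycle.
\end{enumerate}
In this case $\GK H_\omega=\dim G$.
\end{lemma}
\begin{proof}
Let $C\subset H_\omega$ be the coefficient coalgebra of $k\oplus W$. The representation $W^{\otimes d}$ has length at most $(\dim W)^d$, and each composition factor $L$ satisfies $(\dim\omega(L))^2\le\dim C^d$. Hence
\[(\dim\omega(W))^d\le(\dim W)^d(\dim C^d)^{1/2}.\]
If (I) holds, this gives $\dim\omega(W)\le\dim W$. Exchanging $\omega$ and the forgetful functor gives the opposite inequality.

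Exact functors from a comodule category to $\Vect$ correspond to injective comodules. So they are determined by the dimensions of their values on simple objects, and (II) implies (III); compare \cite{EG}. Finally, a cocycle does not change the product of two subcoalgebras. So (III) implies $\GK H_\omega=\GK\OO(G)=\dim G$.
\end{proof}

\begin{definition}
A \textbf{twist} of $G$ is a fiber functor satisfying the conditions of Lemma \ref{growth}.
\end{definition}

The flip of $V\otimes W$ is sent by $\omega$ to an isomorphism
\[R_{V,W}:\omega(V)\otimes\omega(W)\to\omega(W)\otimes\omega(V).\]
These maps have the form $v\otimes w\mapsto\sum w_0\otimes v_0\,r(v_1,w_1)$, where $r$ is the cotriangular form of $H_\omega$. The twist is \textbf{minimal} if $r$ is non-degenerate.

The next proposition is known in characteristic zero \cite{EG,G2}. We give a proof in any characteristic, by an argument of Bezrukavnikov \cite{Be}.

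\begin{proposition}\label{support}
Let $\omega$ be a twist of $G$. There are a closed subgroup scheme $K\subset G$ and a minimal twist $\bar\omega$ of $K$ with $\omega\cong\bar\omega\circ\Res_K$. The pair $(K,\bar\omega)$ is unique up to conjugacy.
\end{proposition}
\begin{proof}
The radical $I$ of $r$ is a Hopf ideal, and $\bar H=H_\omega/I$ is cotriangular. Let $\mathcal{C}$ be its comodule category. The functor $F:\Rep G\to\mathcal{C}$ is exact and symmetric monoidal, and every object of $\mathcal{C}$ is a subquotient of some $F(W)$.

The regular representation gives a commutative algebra $F(\OO(G))$ in the ind-completion of $\mathcal{C}$. Let $A$ be its quotient by a maximal ideal. Then $A$ is a simple $A$-module and $A\otimes F(W)\cong A^{\oplus\dim W}$. So $A\otimes X$ is a direct sum of copies of $A$ for every $X\in\mathcal{C}$. Therefore $X\mapsto\Hom(\mathbf{1},A\otimes X)$ is a symmetric fiber functor over the field $\Hom(\mathbf{1},A)$.

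Since $\mathcal{C}$ is finitely generated and $k$ is algebraically closed, $\mathcal{C}$ has a symmetric fiber functor over $k$ \cite[6.20]{D1}. By Tannaka duality, $F$ is restriction to a closed subgroup scheme $K$, unique up to conjugacy. The forgetful functor $\bar\omega$ of $\mathcal{C}$ is a twist of $K$ because $\GK\bar H<\infty$. It is minimal by construction.

Any other factorization through a minimal twist gives a cotriangular quotient of $H_\omega$ with non-degenerate form. Such a quotient must be $\bar H$, which proves uniqueness.
\end{proof}

We call $K$ the \textbf{support} of $\omega$. To compute with it, fix an embedding $G\subset SL(V)$ with $\dim V=n$ and a basis $e_1,\dots,e_n$ of $E=\omega(V)$. For $W\in\Rep G$, define the \textbf{blocks} $x_{ij}(W)\in\End\omega(W)$ by
\[R_{V,W}(e_j\otimes w)=\sum_i x_{ij}(W)w\otimes e_i.\]
They are natural in $W$. Identify $\omega(V^{\otimes d})$ with $E^{\otimes d}$ and write $R=R_{V,V}$. The entries of $x_{ij}(V^{\otimes d})$ are then polynomials with integer coefficients in the entries of $R$.

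\begin{lemma}\label{blocks}
The functor $\bar\omega$ identifies the $K$-submodules of $W$ with the subspaces of $\omega(W)$ stable under the blocks, preserving dimensions. It identifies $\Hom_K(W,W')$ with the space of linear maps $\omega(W)\to\omega(W')$ that commute with the blocks.
\end{lemma}
\begin{proof}
Every representation of $G$ is a subquotient of a sum of tensor powers of $V$. So the matrix coefficients $t_{ij}$ of $E$ generate the algebra $H_\omega$. The map $h\mapsto r(h,-)$ is an algebra map $H_\omega\to\bar H^*$. Its image is dense, since it separates the points of $\bar H$. So submodules and module maps for $H_\omega$ are the same as subcomodules and comodule maps for $\bar H$. The element $t_{ij}$ acts by $x_{ij}(W)$, and the result follows.
\end{proof}

The two evaluation maps of $W$ give perfect pairings
\[b:\omega(W^*)\otimes\omega(W)\to k,\qquad b':\omega(W)\otimes\omega(W^*)\to k.\]
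Define $u_W\in GL(\omega(W))$ by $b'(w\otimes f)=b(f\otimes u_Ww)$. Then $u$ is a monoidal automorphism of $\omega$. Up to inversion it is the Drinfeld element of $H_\omega$, and $S^2$ acts on the matrix coefficients of $\omega(W)$ by conjugation with $u_W^{\pm1}$. Composing $b'$ with the coevaluation gives
\begin{equation}\label{trace}
\tr(u_W)=\dim W\quad\text{in }k.
\end{equation}

\section{Twists in positive characteristic}\label{charp}

\textbf{In this section $k=\Fp$.}

\begin{theorem}\label{finite}
Every twist of an algebraic group over $\Fp$ has finite support.
\end{theorem}
\begin{proof}
We keep the notation of Section \ref{pre}. The entries of $R$ lie in a finite field $\mathbb{F}_q$. Let $N=p^s$, and let $V^{(s)}$ be the image of the natural map
\[(V^{\otimes N})^{\mathfrak{S}_N}\longrightarrow(V^{\otimes N})_{\mathfrak{S}_N}\]
from invariants to coinvariants of the symmetric group. A multinomial coefficient of total degree $N$ is divisible by $p$ unless it has only one nonzero part. So $V^{(s)}$ is spanned by the $N$-th powers of a basis of $V$. It is the $s$-th Frobenius twist of $V$, and it has dimension $n$.

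Since $\omega$ is exact, $\omega(V^{(s)})$ is the image of the corresponding map for $E^{\otimes N}$, on which $\mathfrak{S}_N$ acts through $R$. This subquotient of $E^{\otimes N}$ is defined over $\mathbb{F}_q$, and so are the blocks acting on it. In a suitable basis, $(x_{ij}(V^{(s)}))_{i,j}$ is therefore a tuple of $n^2$ matrices in $M_n(\mathbb{F}_q)$.

There are only finitely many such tuples. So the same tuple occurs for two integers $s<t$. By Lemma \ref{blocks}, $V^{(s)}\cong V^{(t)}$ as representations of the support $K$.

Let $y_{ij}\in\OO(K)$ be the matrix coefficients of $V$. They generate $\OO(K)$. We have shown that the matrices $(y_{ij}^{p^t})$ and $(y_{ij}^{p^s})$ are conjugate under $GL_n(k)$. So each $y_{ij}^{p^t}$ is a linear combination of monomials of smaller degree. Hence $\OO(K)$ is spanned by the monomials with all exponents less than $p^t$, and $K$ is finite.
\end{proof}

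The next lemma is part of the theory of twists of finite group schemes \cite{M,G1}. We recall the argument because its conclusion is needed in Section \ref{last}.

\begin{lemma}\label{central}
Suppose that a finite group scheme $K$ has a minimal twist. Then $K$ has an irreducible projective representation $P$ such that $\End P$ is isomorphic to the regular representation of $K$.
\end{lemma}
\begin{proof}
The twist $\omega$ makes $\Vect$ a module category over $\Rep K$. Let $B$ be the internal endomorphism algebra of its simple object. The functor $\Hom_K(-,B)\cong\omega(-)^*$ is exact and preserves dimensions, so $B\cong\OO(K)$ as a representation. The $B$-modules in $\Rep K$ form the category $\Vect$, and $B$ has no nonzero proper $K$-stable right ideal.

The category of $B$-bimodules in $\Rep K$ is equivalent to the category of $H_\omega$-modules \cite[\S7.12]{EGNO}. Under this equivalence $W\otimes B$ corresponds to $\omega(W)$, with the action given by $r$. By minimality, $r$ identifies $H_\omega$ with its dual. So every bimodule has the form $W\otimes B$.

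In particular, the free bimodule $B\otimes B$ is a direct sum of copies of $B$ once the $K$-action is forgotten. It follows that $B$ is separable. It also follows that the left and right actions of the center of $B$ on $B\otimes B$ agree, so the center is $k$. Thus $B=\End P$, and $K$ acts through $PGL(P)$. A nonzero proper subrepresentation $P'$ of $P$ would give the $K$-stable right ideal $\Hom(P,P')$. So $P$ is irreducible.
\end{proof}

\begin{corollary}\label{classification}
Let $G$ be an algebraic group over $\Fp$.
\begin{enumerate}
\item[\textup{(I)}] Twists of $G$, up to isomorphism, correspond bijectively to conjugacy classes of pairs $(K,P)$. Here $K\subset G$ is a finite subgroup scheme and $P$ is an irreducible projective representation of $K$ with $(\dim P)^2=|K|$.
\item[\textup{(II)}] Every $\OO(G)^J$ is a finite module over an affine central subalgebra.
\end{enumerate}
\end{corollary}
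\begin{proof}
For finite $K$, the construction of Lemma \ref{central} is a bijection between minimal twists and such projective representations \cite[\S6]{G1}. So (I) follows from Proposition \ref{support} and Theorem \ref{finite}.

For (II), we may assume that $J$ factors through $\OO(K)\otimes\OO(K)$ with $K$ finite. Let $Z$ be the algebra of invariants of $K\times K$, acting on $\OO(G)$ by left and right translation. Then $Z$ is affine and $\OO(G)$ is a finite $Z$-module. The formula for the twisted product gives $z\cdot a=za=a\cdot z$ for $z\in Z$.
\end{proof}

\begin{remark}
The hypothesis on $k$ cannot be dropped. If $q\in k^\times$ is not a root of unity, then the bicharacter $q^{ad-bc}$ of $\mathbb{Z}^2$ defines a minimal twist of a two-dimensional torus.
\end{remark}

\section{Reduction modulo $p$}\label{reduction}

In this section $k$ has characteristic zero and $\omega$ is a twist of $SL(V)$, where $\dim V=n$. A twist of a closed subgroup of $SL(V)$ gives such an $\omega$ by composition with restriction. This changes neither $R$ nor $u_V$.

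Choose a basis of $V$, which gives a form $V_{\mathbb{Z}}$, and a basis of $E=\omega(V)$. Let $D\subset k$ be a finitely generated subring that contains $1/n!$ and the matrix entries of the images under $\omega$ of
\begin{equation}\label{generators}
\mathrm{flip}:V^{\otimes2}\to V^{\otimes2},\qquad\det:V^{\otimes n}\to k,\qquad{\det}^*:k\to V^{\otimes n}.
\end{equation}
The residue field of any maximal ideal of $D$ is finite, of characteristic greater than $n$.

\begin{proposition}\label{reduce}
Let $\mathfrak{m}$ be a maximal ideal of $D$, and embed $D/\mathfrak{m}$ in $\Fp$. There is a twist $\omega_{\mathfrak{m}}$ of $SL_n$ over $\Fp$ whose matrices $R$ and $u_V$ are the reductions of those of $\omega$.
\end{proposition}
\begin{proof}
We construct the functor first on tensor powers, then on tilting modules, and then on all representations.

Step 1. We use the first fundamental theorem of invariant theory over $\mathbb{Z}$ \cite{DP}. It says that the group $\Hom_{SL_n}(V_{\mathbb{Z}}^{\otimes a},V_{\mathbb{Z}}^{\otimes b})$ is spanned by composites of tensor products of identities and the maps \eqref{generators}, and that it commutes with base change. So $\omega$ sends all these morphisms to matrices over $D$. Reducing modulo $\mathfrak{m}$ gives an $\Fp$-linear monoidal functor $\omega_{\mathfrak{m}}$ on the full subcategory of tensor powers of the standard representation over $\Fp$.

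Step 2. Since $p>n$, the exterior powers of the standard representation are summands of its tensor powers. So the tilting modules are exactly the summands of sums of tensor powers \cite[II.E]{Ja}. Hence $\omega_{\mathfrak{m}}$ extends to a monoidal functor on the category $\mathcal{T}$ of tilting modules.

We claim that this functor preserves dimensions. Let $f$ be an equivariant endomorphism of $V_{\mathbb{Z}}^{\otimes a}$. Over $k$ the representation $V^{\otimes a}$ is semisimple, and $\omega$ preserves the dimensions of its simple summands. So $\tr\omega(f)=\tr f$.

An indecomposable tilting module $T$ is defined over $\mathbb{F}_p$. It is therefore the image of the reduction of an idempotent
\[e\in\End_{SL_n}(V_{\mathbb{Z}}^{\otimes a})\otimes\mathbb{Z}_p\]
for some $a$. The $\mathfrak{m}$-adic completion $\widehat D$ is a local $\mathbb{Z}_p$-algebra containing $D$. The matrix $\omega(e)$ over $\widehat D$ is idempotent, with trace $\tr e=\dim T$. Since $\widehat D$ contains $\mathbb{Z}$, its rank is $\dim T$. This proves the claim.

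Step 3. The natural functor $K^b(\mathcal{T})\to D^b(\Rep SL_n)$ is a monoidal equivalence, as for tilting objects in any highest weight category \cite[1.5]{BBM}. So $\omega_{\mathfrak{m}}$ extends to a triangulated monoidal functor $D^b(\Rep SL_n)\to D^b(\Vect)$. We show that it sends a representation $M$ to a complex with cohomology only in degree zero.

Let $\St_s=H^0((p^s-1)\rho)$ be the $s$-th Steinberg module, which is a self-dual tilting module. For large $s$, the weight $(p^s-1)\rho+\mu$ is dominant for every weight $\mu$ of $M$ or $M^*$. By the tensor identity and Kempf's vanishing theorem \cite[II.4]{Ja}, both $\St_s\otimes M$ and its dual then have good filtrations. So $\St_s\otimes M$ is tilting. Hence
\[\omega_{\mathfrak{m}}(\St_s)\otimes\omega_{\mathfrak{m}}(M)\cong\omega_{\mathfrak{m}}(\St_s\otimes M)\]
is concentrated in degree zero. The first factor is a nonzero vector space by Step 2, so $\omega_{\mathfrak{m}}(M)$ is concentrated in degree zero.

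We obtain an exact monoidal functor $\Rep SL_n\to\Vect$. Taking the Euler characteristic of a complex of tilting modules representing $M$ shows that $\dim\omega_{\mathfrak{m}}(M)=\dim M$. So the functor is faithful, and it is a twist.

The assertion about $R$ holds by construction. Since $1/n!\in D$, the representation $V^*\cong\Lambda^{n-1}V$ and its evaluation and coevaluation maps are defined by $D$-linear combinations of the morphisms in Step 1. So the pairings $b$ and $b'$ for $V$ are defined and perfect over $D$, and they reduce to those of $\omega_{\mathfrak{m}}$. Hence $u_V\in GL_n(D)$, and it has the stated reduction.
\end{proof}

\section{The antipode and the support in characteristic zero}

By Theorem \ref{finite}, the twists $\omega_{\mathfrak{m}}$ have finite support. What we need to know about these finite group schemes is contained in the following theorem, which is proved in Section \ref{last}.

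\begin{theorem}\label{key}
Let $K$ be a finite group scheme over $\Fp$ with a minimal twist.
\begin{enumerate}
\item[\textup{(I)}] The order of $u^2$ is a power of $p$.
\item[\textup{(II)}] For every $n$ there is an integer $c(n)\ge n$, independent of $p$ and $K$, with the following property. Suppose that $p>c(n)$, that $K\subset SL(V)$ with $\dim V=n$, and that $V$ and $\End V$ are semisimple $K$-modules. Then every simple $K$-module has dimension at most $c(n)$.
\end{enumerate}
\end{theorem}

\textbf{For the rest of this section $k$ has characteristic zero}, and $\omega$ is a twist of an algebraic group $G\subset SL(V)$ with $\dim V=n$. We use the notation of Section \ref{reduction}.

\begin{theorem}\label{unipotent}
The operator $u_W$ is unipotent for every $W\in\Rep G$. Consequently $S^2$ is unipotent on every finite-dimensional subcoalgebra of $H_\omega$.
\end{theorem}
\begin{proof}
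Let $\mathfrak{m}$ be a maximal ideal of $D$. The twist $\omega_{\mathfrak{m}}$ factors through a minimal twist of a finite group scheme, and the two twists have the same operator $u_V$. By Theorem \ref{key}(I), the reduction of $u_V^2$ has $p$-power order, so it is unipotent. Thus the entries of $(u_V^2-1)^n$ lie in every maximal ideal of $D$. A finitely generated domain has zero Jacobson radical, so $(u_V^2-1)^n=0$.

The eigenvalues of $u_V$ are therefore $\pm1$. There are $n$ of them, and their sum is $n$ by \eqref{trace}. So they all equal $1$.

Since $u$ is natural and monoidal, it is unipotent on all subquotients of sums of tensor powers of $V$, that is, on all representations. Finally, every finite-dimensional subcoalgebra consists of matrix coefficients of some $\omega(W)$, and $S^2$ acts on these by conjugation with $u_W^{\pm1}$.
\end{proof}

The coordinate ring of a pro-algebraic group is a union of coordinate rings of algebraic groups. So Theorem \ref{unipotent} proves the conjecture of \cite{EG} for pro-algebraic groups as well.

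\begin{theorem}\label{reductive}
If the support $K$ of $\omega$ is reductive, then $K^0$ is a torus.
\end{theorem}
\begin{proof}
We show that every simple $K$-module $L$ has dimension at most $c(n)$. This suffices, because a reductive group with a root has simple modules of unbounded dimension. The module $L$ is a summand of $V^{\otimes d}$ for some $d$.

Let $a\in\{1,n,d\}$. Since $K$ is reductive, Lemma \ref{blocks} shows that $E^{\otimes a}$ is a direct sum of subspaces on which the blocks act irreducibly. For $a=d$, one of these subspaces has dimension $\dim L$. Choose a basis of $E^{\otimes a}$ adapted to the decomposition. By Burnside's theorem, finitely many words in the blocks span the full endomorphism algebra of each summand. This is witnessed by a nonzero determinant for each summand.

Enlarge $D$ so that it contains the entries of the three change of basis matrices and of their inverses, the inverses of these determinants, and $1/c(n)!$. Let $\mathfrak{m}$ be any maximal ideal of $D$. Its residue characteristic $p$ exceeds $c(n)$. Modulo $\mathfrak{m}$, the three decompositions remain decompositions into irreducible summands of the same dimensions.

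Let $K_{\mathfrak{m}}\subset SL_n$ be the support of $\omega_{\mathfrak{m}}$, and let $\overline V$ be the standard representation over $\Fp$. The group scheme $K_{\mathfrak{m}}$ is finite by Theorem \ref{finite}. The blocks of $\omega_{\mathfrak{m}}$ on tensor powers are the reductions of those of $\omega$, because they depend only on $R$.

By Lemma \ref{blocks} applied to $\omega_{\mathfrak{m}}$, the $K_{\mathfrak{m}}$-modules $\overline V$ and $\overline V^{\otimes n}$ are semisimple, and $\overline V^{\otimes d}$ has a simple summand of dimension $\dim L$. The module $\End\overline V\cong\overline V\otimes\Lambda^{n-1}\overline V$ is a quotient of $\overline V^{\otimes n}$, so it is semisimple. Theorem \ref{key}(II) now gives $\dim L\le c(n)$.
\end{proof}

\begin{corollary}
Let $G$ be connected and reductive.
\begin{enumerate}
\item[\textup{(I)}] If $G$ has a minimal twist, then $G$ is a torus.
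\item[\textup{(II)}] Every twist of $G$ comes from a proper parabolic subgroup or from a subgroup whose identity component is a torus.
\end{enumerate}
\end{corollary}
\begin{proof}
Statement (I) is the case $K=G$ of Theorem \ref{reductive}. For (II), a closed subgroup with nontrivial unipotent radical lies in a proper parabolic subgroup by the Borel-Tits theorem.
\end{proof}

\section{Compact quantum groups}

In this section $k=\mathbb{C}$ and $G$ is a compact Lie group. We identify $\Rep G$ with the representation category of the complexification $G_{\mathbb{C}}$. A \textbf{unitary twist} is a unitary monoidal functor from $\Rep G$ to Hilbert spaces that preserves dimensions.

Unitary twists correspond to unitary $2$-cocycles on the dual of $G$, and to ergodic actions of $G$ of full multiplicity on von Neumann algebras \cite{W2,L,BDV}. A twist that factors through restriction to a closed subgroup corresponds to an induced cocycle and to an induced action. By Lemma \ref{growth}, the algebras $H_\omega$ of unitary twists are exactly the Hopf $*$-algebras of finite GK-dimension attached to compact quantum groups unitarily monoidally equivalent to $G$.

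\begin{theorem}\label{compact}
Every unitary twist of $G$ is obtained from a unitary twist of a closed subgroup $L\subset G$ such that $L^0$ is a torus.
\end{theorem}
\begin{proof}
Choose a faithful unitary representation $V$ of determinant one and an orthonormal basis of $\omega(V)$. For $W\in\Rep G$, let $A\subset\End\omega(W)$ be the unital algebra generated by the blocks. The matrix $(x_{ij}(W))\in M_n(A)$ is unitary because $R_{V,W}$ is. Its inverse lies in the finite-dimensional algebra $M_n(A)$. So $A$ is closed under adjoints.

Let $K\subset G_{\mathbb{C}}$ be the support. By Lemma \ref{blocks}, every $W$ is a semisimple $K$-module, and the spaces $\bar\omega(\Hom_K(W,W'))$ are closed under adjoints. So $K$ is reductive, and $\Rep K$ is a symmetric C$^*$-tensor category for which $\Res_K$ and $\bar\omega$ are unitary.

By the Doplicher-Roberts theorem \cite{DR}, $\Res_K$ is unitarily equivalent to restriction to a closed subgroup $L\subset G$ with $L_{\mathbb{C}}\cong K$. By Theorem \ref{reductive}, $L^0$ is a torus.
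\end{proof}

\begin{corollary}
If $G$ has an ergodic action of full multiplicity on a factor, then $G^0$ is abelian.
\end{corollary}
\begin{proof}
The center of an algebra induced from $L$ contains $L^\infty(G/L)$. So the subgroup $L$ in Theorem \ref{compact} equals $G$.
\end{proof}

\begin{corollary}\label{SUn}
Let $H$ be the Hopf $*$-algebra of a compact quantum group of Kac type with the same fusion rules and dimensions as $SU(n)$. Then $H$ is a quotient of $\OO(U(n))^J$, where $J$ is a unitary cocycle induced from a closed subgroup whose identity component is a torus.
\end{corollary}
\begin{proof}
We use the theorem of Kazhdan and Wenzl \cite{KW} in its unitary form \cite{Jo}. The category $\mathcal{C}$ of unitary $H$-comodules is $\Rep SU_q(n)$, with the associator multiplied by a $3$-cocycle on the grading group $\mathbb{Z}/n$. In the Kac case quantum and ordinary dimensions agree, so $q=1$.

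The $3$-cocycle becomes a coboundary on $\mathbb{Z}$, which is the grading group of $\Rep U(n)$. Hence restriction from $U(n)$ to $SU(n)$ carries the structure of a unitary monoidal functor $\Rep U(n)\to\mathcal{C}$. Every simple object lies in its image. Composing with the forgetful functor of $\mathcal{C}$ gives a unitary twist $\omega$ of $U(n)$ and a surjection $H_\omega\to H$. Now apply Theorem \ref{compact}.
\end{proof}

\section{Proof of Theorem \ref{key}}\label{last}

In this section $k=\Fp$, the finite group scheme $K$ has a minimal twist, and $P$ is given by Lemma \ref{central}. Put $\Gamma=K(k)$, so that $K=K^0\rtimes\Gamma$. The order $|K^0|$ is a power of $p$.

Let $\widetilde K$ be the central extension of $K$ by $\mathbb{G}_m$ that acts linearly on $P$. For a subgroup scheme $N\subset K$, let $\widetilde N$ be its preimage. The \textbf{twisted group algebra} $A(N)$ is the dual of the space of functions on $\widetilde N$ that have weight one for $\mathbb{G}_m$. It has dimension $|N|$ and is a subalgebra of $A(K)$.

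Since $P$ is irreducible, the map $A(K)\to\End P$ is surjective. Both sides have dimension $|K|$, so
\begin{equation}\label{simple}
A(K)=\End P.
\end{equation}
As $\End P$ is the regular representation, the only elements of $A(K)$ invariant under conjugation by $K$ are the scalars.

\begin{lemma}\label{clifford}
The algebra $A(K^0)$ is semisimple, and $\Gamma$ permutes its simple factors transitively. The number of these factors and their degree $m$ are powers of $p$. The stabilizer $\Gamma_0\subset\Gamma$ of a factor has order prime to $p$.
\end{lemma}
\begin{proof}
The algebra $A(K)$ is a crossed product of $A(K^0)$ by $\Gamma$, and it is simple by \eqref{simple}. The radical of $A(K^0)$ is $\Gamma$-stable and generates a nilpotent ideal of $A(K)$, so it is zero. The sum of a $\Gamma$-orbit of primitive central idempotents of $A(K^0)$ is central in $A(K)$, so there is only one orbit. Counting dimensions gives $|K^0|=[\Gamma:\Gamma_0]\,m^2$. Hence both factors on the right are powers of $p$.

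Let $e$ be the idempotent of the factor fixed by $\Gamma_0$. The simple algebra $eA(K)e$ is a crossed product of $M_m(k)$ by $\Gamma_0$. By the Skolem-Noether theorem it is isomorphic to $M_m(k)\otimes k^\beta\Gamma_0$ for some $2$-cocycle $\beta$. So $k^\beta\Gamma_0$ is semisimple.

Let $Q$ be a Sylow $p$-subgroup of $\Gamma_0$. Since $k^\times$ is uniquely $p$-divisible, $\beta$ is a coboundary on $Q$. The algebra $k^\beta\Gamma_0$ is free over $kQ$ and contains it as a bimodule summand. So $kQ$ is semisimple, and $Q=1$.
\end{proof}

\begin{lemma}\label{modular}
The modular character $\delta:K\to\mathbb{G}_m$ of the Hopf algebra $k[K]$ has $p$-power order.
\end{lemma}
\begin{proof}
Every character of $K^0$ has $p$-power order, so it suffices to show that $\delta$ is trivial on $\Gamma$. Let $\chi$ be the character by which $\Gamma$ acts, through conjugation, on the one-dimensional socle of $\OO(K^0)$. Then $\Gamma$ acts on the integral of $k[K^0]$ by $\chi^{-1}$. Since $k[K]=k[K^0]\rtimes\Gamma$, the restriction of $\delta$ to $\Gamma$ is $\chi^{\pm1}$.

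The space $A(K^0)^*$ is a free module of rank one over the local ring $\OO(K^0)$, and $\Gamma$ acts trivially on its fiber at the identity. So its socle is spanned by a functional $\lambda$ on which $\Gamma$ acts by $\chi$. The algebra $A(K^0)$ is a Galois object for $k[K^0]$, and $\lambda$ is its integral. Hence the form $(x,y)\mapsto\lambda(xy)$ is non-degenerate \cite{KT}.

Let $\tau$ be the sum of the matrix traces of the simple factors of $A(K^0)$. It is $\Gamma$-invariant and non-degenerate. So $\lambda=\tau(z\,\cdot)$ for an invertible element $z$, and $\gamma\cdot z=\chi(\gamma)z$ for $\gamma\in\Gamma$.

An element $\gamma\in\Gamma_0$ acts on its factor $M_m(k)$ by an inner automorphism. Taking the determinant of the component of $z$ in that factor gives $\chi(\gamma)^m=1$. As $m$ is a power of $p$, we get $\chi(\gamma)=1$. Since $\Gamma_0$ has $p$-power index, the image of $\chi$ is a $p$-subgroup of $k^\times$. So $\chi$ is trivial.
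\end{proof}

\begin{lemma}\label{casimir}
If $p>2$, then $\Lie K$ has no nonzero $K$-stable ideal whose Killing form is non-degenerate.
\end{lemma}
\begin{proof}
Suppose that $\mathfrak{s}$ is such an ideal. A Lie algebra with non-degenerate Killing form is perfect and has only inner derivations. Hence its central extensions split. The derived algebra of the preimage of $\mathfrak{s}$ in $\Lie\widetilde K$ is therefore a $K$-stable copy of $\mathfrak{s}$ inside $A(K)$.

Let $x_1,\dots,x_\ell$ be a basis of this copy that is orthonormal for the Killing form. The Casimir element $\sum x_i^2\in A(K)$ is $K$-invariant, so it is a scalar. On the other hand, the twisted group algebra of the Frobenius kernel of $K$ is a reduced enveloping algebra of $\Lie K$. It has a PBW basis with exponents less than $p$. So $1,x_1^2,\dots,x_\ell^2$ are linearly independent, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
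(I) The dual $T$ of $H_\omega$ is a finite-dimensional triangular Hopf algebra. It is the algebra $k[K]$ with a twisted coproduct. Its modular character is $\delta$, and twisting does not change the product of characters. So $\delta$ has $p$-power order in $T^*$, by Lemma \ref{modular}.

Let $g\in T$ be the distinguished group-like element, let $\mathcal{R}\in T\otimes T$ be the universal R-matrix, and put $g_\delta=(\delta\otimes\mathrm{id})(\mathcal{R})$. By the formula of Drinfeld and Radford \cite{R}, $uS(u)^{-1}$ is a product of $g^{\pm1}$ and $g_\delta^{\pm1}$. Since $u$ is group-like, $uS(u)^{-1}=u^2$.

By minimality, $f\mapsto(f\otimes\mathrm{id})(\mathcal{R})$ is an isomorphism of Hopf algebras $T^{*\mathrm{cop}}\to T$. It preserves distinguished group-like elements up to inversion, so $g=g_\delta^{\pm1}$. Hence $u^2$ is a power of $g_\delta$, and it has $p$-power order.

(II) In characteristic zero, Cartan's criterion shows that no nonzero perfect Lie algebra of dimension at most $n^2$ has zero Killing form. This is a first-order statement about algebraically closed fields. So it also holds in every characteristic greater than some $p_0(n)$.

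Let $j(n)$ be Jordan's constant, so that every finite subgroup of $GL_n(\mathbb{C})$ has an abelian subgroup of index at most $j(n)$. The same holds for finite subgroups of $GL_n(k)$ of order prime to $p$, because their representations lift to characteristic zero. We take
\[c(n)=\max\{2,\ p_0(n),\ n!\,j(n)^2\}.\]

Step 1: the Lie algebra $\mathfrak{k}=\Lie K$ is abelian. It is a $K$-submodule of $\End V$, so it is a direct sum of simple $K$-submodules. Each of these is an ideal, and distinct summands commute. Let $\mathfrak{s}$ be one of them. Since $[\mathfrak{s},\mathfrak{s}]$ is $K$-stable, $\mathfrak{s}$ is abelian or perfect. If it is perfect, its Killing form is nonzero because $p>p_0(n)$. The radical of this form is $K$-stable, so the form is non-degenerate. This contradicts Lemma \ref{casimir}.

Step 2: the group scheme $K^0$ is diagonalizable. Let $\mathcal{A}\subset\End V$ be the unital algebra generated by $\mathfrak{k}$. It is commutative and $K$-stable. Since $p>n$, its nilradical $\mathcal{N}$ is the radical of the form $\tr_V(xy)$ on $\mathcal{A}$. So $\mathcal{N}$ is $K$-stable as well.

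If $V'\subset V$ is a simple $K$-submodule, then $\mathcal{N}V'$ is a proper $K$-submodule of $V'$, and hence zero. As $V$ is semisimple, $\mathcal{N}=0$. Thus $\mathfrak{k}$ has no nonzero nilpotent element, and $K^0$ has no subgroup isomorphic to $\alpha_p$. A connected group scheme with this property is diagonalizable \cite[IV, \S3, 3.7]{DG}.

Step 3: $K$ has a commutative subgroup scheme of index at most $c(n)$. The group $\Gamma$ permutes the weights of $K^0$ on $V$, and these generate the character group of $K^0$. So the centralizer $\Gamma_1$ of $K^0$ in $\Gamma$ has index at most $n!$.

Taking commutators in $\widetilde K$ defines a homomorphism
\[\Gamma_1\longrightarrow\Hom(K^0,\mathbb{G}_m),\]
whose target is an abelian $p$-group. Its kernel $\Gamma_2$ acts trivially on $A(K^0)$. So $\Gamma_2\subset\Gamma_0$, and the order of $\Gamma_2$ is prime to $p$ by Lemma \ref{clifford}. A Sylow $p$-subgroup $Q$ of $\Gamma_1$ therefore maps isomorphically onto $\Gamma_1/\Gamma_2$. In particular $Q$ is abelian.

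By Jordan's theorem and the Chermak-Delgado theorem \cite[1.41]{I}, $\Gamma_2$ has a characteristic abelian subgroup $\Lambda$ of index at most $j(n)^2$. This subgroup is diagonalizable on $V$ and is normalized by $Q$. The $p$-group $Q$ permutes the weight spaces of $\Lambda$, of which there are at most $n<p$. So it fixes each of them, and it centralizes $\Lambda$.

It follows that $C=K^0\times\Lambda Q$ is commutative, and its index in $K$ is at most $n!\,j(n)^2$. A simple $K$-module contains a one-dimensional $C$-submodule. It is then a quotient of the module $k[K]\otimes_{k[C]}k$ induced from that character, so its dimension is at most $c(n)$.
\end{proof}

\end{document}
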